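\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}
\newtheorem*{examples*}{Examples}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}

\title[Negative bundles via the quantum cohomology of the base]{Symplectic cohomology of negative bundles via the quantum cohomology of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=\mathrm{Tot}(L\to B)$ be a monotone negative line bundle. Ritter showed that $SH^*(M)$ is the localization of $QH^*(M)$ at $c_1(L)$. We compute both rings from $QH^*(B)$, for any closed symplectic base and in any characteristic. In particular $SH^*(M)\cong QH^*(B)[c_1(L)^{-1}]$ as graded rings.

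We prove that the first Chern class of a Fano manifold is never nilpotent in quantum cohomology. Hence, in characteristic zero, $SH^*(M)\neq 0$ for every monotone negative line bundle over a Fano manifold.

For negative vector bundles $E$ we obtain $QH^*$ and $SH^*$ from $QH^*(\P(E))$ by setting the hyperplane class to zero. The results also hold for a class of non-monotone bundles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{From the total space to the base}
Let $(B,\omega_B)$ be a closed connected symplectic manifold, and let
$$\boxed{M=\mathrm{Tot}(\pi:L\to B),\qquad c=c_1(L)=-n[\omega_B],\quad n>0}$$
be a negative line bundle. The main theorem of Ritter \cite{R1} says that, under a weak$^+$ monotonicity assumption, the symplectic cohomology $SH^*(M)$ is the quotient of the quantum cohomology $QH^*(M)$ by the generalized kernel of multiplication by $\pi^*c$. Equivalently,
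\begin{equation}\label{EqRitter}
SH^*(M)\cong QH^*(M)[(\pi^*c)^{-1}].
\end{equation}

Two questions remain. The first is to compute the right hand side. The holomorphic spheres of $M$ lie in $B$, but they are obstructed, and $QH^*(M)$ is a different ring from $QH^*(B)$. The second is to decide whether the right hand side is zero. Both questions are raised in \cite[Section 1.1]{R2}, and are answered there for toric $B$. We answer the first for every monotone $M$, and the second for every monotone $M$ over a Fano manifold.

If $\omega_B$ vanishes on $\pi_2(B)$ then $SH^*(M)=0$ \cite{Oancea}. Otherwise we normalize $\omega_B(\pi_2(B))=\Z$, so that $n$ is an integer. Then $M$ is monotone exactly when $c_1(TB)=N_B\,\omega_B$ on $\pi_2(B)$ for an integer $N_B>n$. Let $q$ and $t$ be the Novikov variables of $B$ and $M$, in degrees $2N_B$ and $2(N_B-n)$. Throughout, $\K$ is $\Z$ or any field.

\begin{theorem}\label{ThmLine}
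Let $M$ be a monotone negative line bundle as above. There is an isomorphism of graded $\K[t]$-algebras
$$\boxed{QH^*(M;\K[t])\;\cong\; QH^*(B;\K[q])[t]\,\big/\,(q-t\,c^{\,n})}$$
taking $\pi^*c$ to $c$, where $c^n$ is a quantum power. If $\K$ is a field, there is an isomorphism of graded rings
$$\boxed{SH^*(M)\;\cong\; QH^*(B;\K[q,q^{-1}])[c^{-1}]}$$
under which $t$ corresponds to $q\,c^{-n}$.
\end{theorem}

So one may replace $M$ by $B$ on the right of \eqref{EqRitter}, provided one changes the action of the Novikov variable.

\begin{example*}
For $\mathcal{O}(-n)\to\P^m$ with $1\leq n\leq m$, the relation $h^{m+1}=q$ becomes $h^{m+1}=t(-nh)^n$, in agreement with \cite{R1,R2}.
\end{example*}

\subsection{Non-vanishing over a Fano base}
By Theorem \ref{ThmLine}, $SH^*(M)=0$ if and only if $c$ is nilpotent in $QH^*(B)$. It has been conjectured that quantum multiplication by $c_1(TB)$ has a non-zero eigenvalue for every Fano manifold: see Jo--Kang \cite[Section 1.3]{JK}, who refer to \cite{GHIKLS}. The toric case is due to Galkin \cite{Galkin}. We prove the conjecture.

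\begin{theorem}\label{ThmFano}
Let $B$ be a smooth complex projective variety of positive dimension with $K_B^{-1}$ ample. Then $c_1(TB)$ is not nilpotent in the small quantum cohomology $QH^*(B;\Q)$, with all Novikov variables set to $1$.
\end{theorem}

\begin{corollary}\label{CorNonzero}
Let $B$ be smooth projective of positive dimension. Let $L$ be a holomorphic line bundle with $L^{-1}$ and $K_B^{-1}\otimes L$ ample, and let $\omega_B$ be a K\"ahler form whose class is proportional to $-c_1(L)$. Then
$$\boxed{SH^*(M)\neq 0}$$
in characteristic $0$, and in all but finitely many positive characteristics.
\end{corollary}

This makes the Kodaira vanishing theorem of \cite{R1} sharp. Take $B$ Fano with $c_1(TB)=N_B[\omega_B]$, in characteristic $0$. If $n\geq N_B$ then $|t|\leq 0$, so $\pi^*c$ is nilpotent for degree reasons. Thus, for all $n$ for which \cite{R1} defines $SH^*(M)$,
$$SH^*(M)\neq 0\iff n<N_B.$$

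\subsection{Negative vector bundles and non-monotone bundles}
Now let $M=\mathrm{Tot}(E\to B)$ for a vector bundle of rank $r\geq 1$ which is negative with respect to an almost complex structure $J_B$ (Definition \ref{DefNeg}). Put $e=\pi^*c_r(E)$.

\begin{definition}\label{DefJmon}
$M$ is \emph{$J$-monotone} if $B$ has a symplectic form $\sigma$, compatible with $J_B$, such that $\sigma(A)=c_1(TM)(A)$ for all $A\in\pi_2(B)$.
\end{definition}

A monotone $M$ is $J$-monotone, with $\sigma$ a multiple of $\omega_B$. So is every $M$ in Corollary \ref{CorNonzero}, although such an $M$ need not be weak$^+$ monotone.

Let $X=\P(E)$ be the bundle of lines in $E$, with projection $\pi_X$ and hyperplane class $p=c_1(\mathcal{O}(1))$. Let $\Lambda$ be the Novikov ring of $M$, and let $\Lambda_+$ be the subring spanned by $1$ and the monomials $T^A$ of positive degree (see \ref{SubCoeff}). Introduce a variable $u$ of degree $2r$, and count spheres of class $C$ in $X$ with weight $T^{\pi_{X*}C}u^{p(C)}$. Put
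$$\xi=p\quad\textrm{if } r\geq 2,\qquad\qquad \xi=u-c_1(E)\quad\textrm{if } r=1 \textrm{ (when $X=B$)}.$$

\begin{theorem}\label{ThmMain}
If $M$ is $J$-monotone, there is an isomorphism of graded $\Lambda_+$-algebras
$$\boxed{QH^*(M;\Lambda_+)\;\cong\; QH^*(X;\Lambda_+[u])/(\xi)}$$
taking $e$ to $u$. If $\K$ is a field, it induces an isomorphism of $\Lambda$-algebras
$$\boxed{SH^*(M)\;\cong\; QH^*(X;\Lambda[u,u^{-1}])/(\xi)}$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ThmLine} from Theorem \ref{ThmMain}]
Here $\Lambda_+=\K[t]$ and $\Lambda=\K[t,t^{-1}]$. Since $p=-c$, a sphere of area $1$ in $B$ has weight $tu^n$. So
$$QH^*(B;\Lambda_+[u])=QH^*(B;\K[q])[t,u]/(q-tu^n),$$
and setting $u=c$ gives the first formula. In this quotient, inverting $t$ and $c$ is the same as inverting $q$ and $c$. The relation then eliminates $t$.
\end{proof}

\subsection{The rank of $SH^*(M)$}
For a line bundle, consider quantum multiplication by $c$ on $QH^*(B)$, with one monomial $q^A$ for each class $A$ in the group $\Gamma$ of \ref{SubCoeff}. Write $\det(1-c\,*)=\sum_A a_Aq^A$.

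\begin{corollary}\label{CorRank}
For a $J$-monotone negative line bundle and any field $\K$,
$$\boxed{\mathrm{rank}_\Lambda\, SH^*(M)=\max\{c_1(TM)(A): a_A\neq 0\}}$$
So $SH^*(M)=0$ if and only if $c$ is nilpotent in $QH^*(B)$. In the situation of Theorem \ref{ThmLine} the rank is $(1-n/N_B)\,d$, where $d$ is the number of non-zero eigenvalues of $c\,*$ on $QH^*(B)$, counted with multiplicity.
\end{corollary}
\begin{proof}
By Theorem \ref{ThmMain}, $SH^*(M)$ is the cokernel of $u-c\,*$ on a free $\Lambda[u^{\pm1}]$-module of rank $\ell=\dim H^*(B)$. Pass to the fraction field of $\Lambda$. By the Smith normal form, the dimension of the cokernel is the difference between the highest and the lowest power of $u$ in the determinant.

By homogeneity, $\det(x-c\,*)=\sum a_Aq^Ax^{\ell-c_1(TB)(A)}$. Substituting $x=u$ and $q^A=T^Au^{-c(A)}$ gives $\sum a_AT^Au^{\ell-c_1(TM)(A)}$. Here $a_0=1$, and every other class that occurs has $c_1(TM)(A)>0$. This proves the formula. In the monotone case $\det(1-c\,*)$ has degree $d/N_B$ in $q$.
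\end{proof}

\begin{examples*} Work in characteristic $0$.
\begin{enumerate}
\item For $\mathcal{O}(-n)\to\mathrm{Gr}(k,m)$ with $0<k<m$ and $n<m$, the eigenvalues are proportional to the sums of $k$ distinct $m$-th roots of unity. If $m$ is prime none of these sums vanishes, so the rank is $(1-\frac nm)\binom mk$.
\item For $\mathcal{O}(-1,-1)\to\P^1\times\P^2$, which is not weak$^+$ monotone, the determinant involves only monomials $q_1^iq_2^j$ with $2i+3j\leq 6$, and $q_2^2$ occurs. As $c_1(TM)=(1,2)$, the rank is $4$.
\end{enumerate}
\end{examples*}

\subsection{The role of monotonicity}
Some positivity is needed. By Theorem \ref{ThmFano}, the second formula of Theorem \ref{ThmLine} fails over $\Q$ for the canonical bundle of every Fano manifold, where $SH^*(M)=0$. On the other hand, for line bundles over K\"ahler manifolds Theorem \ref{ThmLine} covers every case in which \eqref{EqRitter} has a non-zero answer.

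\begin{proposition}\label{PropRest}
Let $M$ be a negative line bundle which is weak$^+$ monotone but not monotone. Let $N$ be its minimal Chern number and $b=\dim_\C B$. If $B$ is K\"ahler, or if $N\neq b$, then $SH^*(M)=0$.
\end{proposition}
\begin{proof}
If $\omega$ or $c_1(TM)$ vanishes on $\pi_2(M)$ this is in \cite{R1}. The remaining case is $N\geq b$. The part of multiplication by $\pi^*c$ in class $A$ maps $H^j$ to $H^{j+2-2c_1(TM)(A)}$. If only classes with $c_1(TM)(A)\leq 0$ contribute, then $\pi^*c$ is nilpotent and \eqref{EqRitter} applies.

If $N>b$, a class with $c_1(TM)(A)>0$ could only contribute to $H^0$. That contribution is zero, because the point constraint can be moved to infinity.

If $B$ is K\"ahler, it is projective and $L^{-1}$ is ample. Suppose that a class with $c_1(TM)(A)>0$ contributes. Then $K_B\otimes L^{-1}$ is not nef, so by the cone theorem it is negative on a $K_B$-negative extremal ray. Every rational curve in that ray has anticanonical degree at least $N+1\geq b+1$. The Ionescu--Wi\'sniewski inequality \cite{Wis} says that the locus of the ray and a non-trivial fibre of its contraction have dimensions adding up to at least $b+\mathrm{length}-1\geq 2b$. So $B$ is contracted to a point. It is therefore Fano with $b_2(B)=1$, and $M$ is monotone, contrary to assumption.
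\end{proof}

We do not obtain a formula for arbitrary negative bundles, where one expects corrections by a mirror map. Nor do we prove non-vanishing for non-algebraic bases or for general bundles of higher rank.

\subsection{Comparison with earlier work}
The substitution $q\mapsto tc^n$ was found by Ritter \cite{R2} for toric $B$, by comparing Batyrev presentations. For monotone $B$, Albers--Kang \cite{AK} computed the Rabinowitz Floer homology of the circle bundles in $M$. At one radius, over a field, it is additively the Floer homology of $B$ modulo the generalized kernel of $c$. Related computations are in \cite{Ven,JK}. For projective $B$ and complex coefficients, Coates--Givental \cite{CG} determine the Gromov--Witten theory of $M$ from that of $B$, and Iritani--Koto \cite{IK} identify the equivariant quantum $D$-module of $E$ with that of $\P(E)$ up to a mirror map, when $E^\vee$ is globally generated. Theorem \ref{ThmMain} is a counterpart of that identification for symplectic bases and integer coefficients.

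Our proof uses the sphere bundle as a Lagrangian correspondence between $M$ and $X$. Such correspondences appear in Perutz's Gysin sequence \cite{Perutz}, and in work on Teleman's conjecture on symplectic quotients \cite{LLL,PT}. Lemma \ref{LemRel} is related to the formulas of Charette--Cornea \cite{CC} and Tonkonog \cite{Ton} for the closed-open image of a Seidel element. What makes the argument work here is that $u$ is not inverted. The Floer cohomology of the correspondence is then all of $QH^*(M)$, and no equivariant theory is needed.

Theorem \ref{ThmFano} rests on the integrality of the mirror map of $K_B$. The idea of reading that map from curves in $\P(K_B\oplus\mathcal{O})$ is due to Chan and Chan--Lau--Tseng \cite{Chan,CLT}, for toric $B$. Enumerative descriptions of quantum periods, under additional hypotheses, were given by Mandel \cite{Mandel} and Johnston \cite{Johnston}.

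\subsection{Outline of the paper, Conventions}
Section \ref{SecNeg} fixes the geometry and the coefficients. Section \ref{SecLag} studies the sphere bundle, and Section \ref{SecProof} proves Theorem \ref{ThmMain}. Section \ref{SecFano} proves Theorem \ref{ThmFano}, independently of the earlier sections, and then Corollary \ref{CorNonzero}.

\textbf{Conventions.} As in \cite{R1}, $SH^*(M)$ denotes the summand generated by contractible orbits. We identify $H^*(M)=H^*(B)$ and write $b=\dim_\C B$.

\section{Negative bundles and their quantum cohomology}\label{SecNeg}

\subsection{Definition and properties}
Let $\pi:E\to B$ be a Hermitian vector bundle of rank $r$ with a unitary connection. Define a $1$-form on $M$ by $\lambda_w=\frac1{2\pi}\mathrm{Re}\langle iw,\cdot\rangle$, applied to the vertical part of a vector, and let $\Omega=d\lambda$. On each fibre $\Omega$ is the standard form, scaled so that the unit disc has area $1$. An almost complex structure $J_B$ lifts by the connection to $J_M=J_B\oplus i$.

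\begin{definition}\label{DefNeg}
$E$ is \emph{negative} with respect to an $\omega_B$-compatible $J_B$ if the metric and connection can be chosen so that $\Omega(\cdot,J_M\cdot)$ is a Riemannian metric away from the zero section. The symplectic form of $M$ is then $\omega=\pi^*\omega_B+\Omega$.
\end{definition}

This includes, up to rescaling, the negative line bundles and vector bundles of \cite[Sections 7, 11]{R1}. Since $-d(d|w|^2\circ J_M)=4\pi\Omega$, the function $|w|^2$ satisfies the maximum principle on $J_M$-holomorphic curves.

Let $\Sigma=\{|w|=1\}$, and let $\rho:\Sigma\to X=\Sigma/S^1$ be the quotient by rotation in the fibres. Then $\lambda|_\Sigma$ is a connection form for the circle bundle of $\mathcal{O}(-1)$, so
$$\Omega|_\Sigma=\rho^*\omega_\P,\qquad [\omega_\P]=p.$$
The restriction of $J_M$ to $\ker\lambda|_\Sigma$ descends to an $\omega_\P$-compatible structure $J_X$, for which $\pi_X$ is holomorphic. Also $c_1(TX)=\pi_X^*c_1(TM)+rp$.

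From now until the end of Section \ref{SecProof}, $M$ is $J$-monotone. Then
$$\omega_M'=\pi^*\sigma+r\Omega,\qquad \omega_X'=\pi_X^*\sigma+r\omega_\P$$
are symplectic forms compatible with $J_M$ and $J_X$, and each agrees with the first Chern class on spheres. So the quantum products of $M$ and $X$ are defined over $\Z$ by the usual methods for monotone manifolds \cite{MS}.

\subsection{Coefficient rings}\label{SubCoeff}
Let $\Gamma=\pi_2(B)/(\ker\omega_B\cap\ker c_1(TM))$, and give $T^A$ the degree $2c_1(TM)(A)$. The graded Novikov ring $\Lambda$ is the completion of $\K[\Gamma]$, in each degree, in the direction $\omega_B\to+\infty$. Put
$$\Gamma_+=\{0\}\cup\{A\in\Gamma:c_1(TM)(A)>0\},\qquad \Lambda_+=\K[\Gamma_+],\qquad \boxed{R=\Lambda_+[u]}$$
with $|u|=2r$. Let $\m\subset\Lambda_+$ be the ideal spanned by the $T^A$ with $A\neq0$. The ring $R$ is non-negatively graded, with $\K$ in degree $0$.

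By Gromov compactness, a class contributing to the quantum product of $M$ or $X$ is represented by a stable curve for $J_M$ or $J_X$. The projection of that curve to $B$ is $J_B$-holomorphic, so its class lies in $\Gamma_+$. Also $p\geq 0$ on $J_X$-curves. Hence $QH^*(M;\Lambda_+)$ and $QH^*(X;R)$ are defined.

\begin{lemma}\label{LemGen}
The $\Lambda_+$-linear map $\iota:H^*(B)\otimes\Lambda_+\to QH^*(X;R)/(\xi)$ given by $\pi_X^*$ is surjective.
\end{lemma}
\begin{proof}
By induction on the degree, it suffices to prove this modulo $\m$. Then only curves with constant projection to $B$ contribute. If $r=1$ the target becomes $H^*(B)[u]/(u-c_1(E))=H^*(B)$.

Let $r\geq2$. Spheres in the fibres of $\pi_X$ are regular for $J_X$, and all their marked points lie over the same point of $B$. So the product is $H^*(B)$-linear modulo $\m$. For degree reasons the quantum and ordinary powers of $p$ agree below the $r$-th. The $r$-th quantum power is $p^r+u$, since two points of a fibre lie on one line. By the projective bundle formula,
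$$QH^*(X;R)/\m=H^*(B)[p,u]\big/\big(p^r+c_1(E)p^{r-1}+\cdots+c_r(E)-u\big).$$
Setting $p=0$ leaves $H^*(B)$.
\end{proof}

\subsection{Symplectic cohomology as a localization}
Let $\K$ be a field.

\begin{theorem}[Ritter {\cite[Theorem 1, Section 11]{R1}, \cite{R2}}]\label{ThmRitter}
For a weak$^+$ monotone negative bundle, the canonical map $QH^*(M;\Lambda)\to SH^*(M)$ induces an isomorphism of $\Lambda$-algebras $QH^*(M;\Lambda)[e^{-1}]\cong SH^*(M)$.
\end{theorem}

This suffices for Theorem \ref{ThmLine}. For general $J$-monotone $M$ we must specify the almost complex structures. Let $\mathcal{J}$ be a small $C^0$-ball about $J_M$ in the space of $\omega$-compatible structures equal to $J_M$ at infinity. It is contractible and invariant under rotation, and its elements are tamed by $\omega_M'$. We define $SH^*(M)$ as in \cite{R1}, using structures in $\mathcal{J}$. For weak$^+$ monotone $M$ this is the group of \cite{R1}. Otherwise we regard $J_B$ as part of the data.

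\begin{lemma}\label{LemLoc}
The conclusion of Theorem \ref{ThmRitter} holds for $J$-monotone $M$.
\end{lemma}
\begin{proof}
The maximum principles of \cite{R1} use only that $J=J_M$ at infinity. In \cite[Sections 2--5]{R1}, energy bounds come from the Novikov ring, and weak$^+$ monotonicity serves to control sphere bubbles. For every $J\in\mathcal{J}$, each non-constant $J$-sphere has positive $\omega'_M$-area and hence Chern number at least $1$. So bubbling is controlled in all families exactly as in the monotone case. The generic choices, homotopies and pull-backs by rotation used there can all be made inside $\mathcal{J}$. Those sections therefore give $SH^*(M)\cong QH^*(M;\Lambda)[S^{-1}]$, where $S$ is the Seidel element of the rotation.

The element $S$ counts sections of the associated $M$-bundle over $S^2$. Those projecting to the class $A\in\Gamma$ sweep out a compact cycle in $M$ of dimension $2b+2c_1(TM)(A)$. For $A=0$ they are the constant sections, which are regular and contribute $e$ \cite[Sections 10, 11]{R1}. If $A\neq0$ contributes, Gromov compactness gives a stable section for the fibre structure $J_M$. Its projection is a $J_B$-curve, so $c_1(TM)(A)>0$. But $M$ has no homology above degree $2b$. Hence $S=e$.
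\end{proof}

\section{The sphere bundle as a Lagrangian correspondence}\label{SecLag}

\subsection{Monotonicity}
Let
$$W=M\times X,\qquad \omega_W=\omega_M'\oplus(-\omega_X'),\qquad J_0=J_M\oplus(-J_X),$$
and embed $\Sigma$ in $W$ by $x\mapsto(x,\rho(x))$. We have $\omega_W=\sigma_W+r\Omega_W$, where
$$\sigma_W=\pi^*\sigma\oplus(-\pi_X^*\sigma),\qquad \Omega_W=\Omega\oplus(-\omega_\P).$$
Both closed forms vanish on $\Sigma$, so $\Sigma$ is Lagrangian. Both are non-negative on $J_0$-complex lines, and $\Omega_W$ is positive on them away from $B\times X$.

Let $v=(v_1,v_2)$ be a disc in $W$ with boundary on $\Sigma$. The discs $\pi v_1$ and $\pi_Xv_2$ have the same boundary. Reversing the orientation of the second and gluing gives a class $A(v)\in\Gamma$, with $\sigma(A(v))=\int v^*\sigma_W$. Define
$$k(v)=\int v^*\Omega_W,\qquad \boxed{\mathrm{weight}(v)=T^{A(v)}u^{k(v)}}$$
Spheres in $W$ are weighted through $\pi_2(W)\to\pi_2(W,\Sigma)$. Weights depend only on the class in $H_2(W,\Sigma)$. For $x\in\Sigma$, the \emph{fibre disc} $v_x(z)=(zx,\rho(x))$ has weight $u$.

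\begin{lemma}
The number $k(v)$ is an integer, and the Maslov index of $v$ equals the degree of its weight, which is $2\int v^*\omega_W$. So $\Sigma$ is monotone, with even Maslov indices.
\end{lemma}
\begin{proof}
Contract $v_2$ to a point, and lift the homotopy of its boundary through $\rho$. This deforms $v$ to a disc with $v_2$ constant and with boundary on one orbit. So the class of $v$ is the sum of a sphere in $M$ and a multiple of a fibre disc. A sphere of class $A$ in $M$ has $k=0$, as $\Omega$ is exact, and Maslov index $2c_1(TM)(A)$. Along the boundary of a fibre disc, $T\Sigma$ is transported by the differential of the rotation. This has determinant $z^r$, so the Maslov index is $2r$.
\end{proof}

\subsection{Positivity of weights}
We use almost complex structures on $W$ for which the projection to $(M,J_M)$ is holomorphic over $\{|w|\geq2\}$, and Hamiltonian perturbations supported over $\{|w|\leq 2\}$. By the maximum principle, all discs with boundary on $\Sigma$ then lie in one compact set.

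\begin{lemma}\label{LemPos}
Fix a bound on the Maslov index. If the almost complex structure is close enough to $J_0$, and the Hamiltonian perturbation is small enough, then every solution disc within that bound has weight $1$ or weight in $uR$, and every solution sphere has weight in $R$.
\end{lemma}
\begin{proof}
By Gromov compactness it suffices to treat stable $J_0$-holomorphic curves. Each component $v$ has $k(v)\geq0$ and $\sigma(A(v))\geq0$. If $\sigma(A(v))=0$ then both projections to $B$ are constant, so $A(v)=0$. Thus each component has weight in $R$.

The image of a stable disc is connected and meets $\Sigma$. If the stable disc is not constant, some non-constant component therefore meets $\Sigma$. Since $\Omega_W$ is positive near $\Sigma$, that component has $k\geq1$.
\end{proof}

\subsection{The pearl complex}\label{SubPearl}
We recall the Lagrangian quantum cohomology of Biran--Cornea \cite{BC1,BC2}. Orientations are treated in \cite[Chapter 8]{FOOO} and \cite{Zap}. Let $\Sigma\subset W$ be a closed connected oriented monotone Lagrangian. Fix a relative spin structure, that is, an oriented bundle $V\to W$ and a spin structure on $T\Sigma\oplus V|_\Sigma$. Fix a Morse function on $\Sigma$ with a single local minimum $x_0$, and generic auxiliary data. Over the group ring of disc classes the following hold.
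\begin{enumerate}
\item The Morse cochains $CM^*(\Sigma)$ carry the \emph{pearl differential}. It is the Morse differential plus a weighted count of chains of flow lines and non-constant holomorphic discs. Its cohomology is an associative algebra with unit $[x_0]$.
\item There is a chain map $\CO$ from $CM^*(W)$ to the pearl complex. It counts such chains whose first disc, possibly constant, has an interior marked point on a locally finite cycle dual to the input. On cohomology, any generic representative of that cycle may be used. The terms with only a constant disc give the restriction $H^*(W)\to H^*(\Sigma)$.
\item On cohomology, $\CO$ is a unital algebra homomorphism from $QH^*(W)$, where spheres in a class $C$ are counted with the extra sign $(-1)^{w_2(V)(C)}$.
\end{enumerate}

In our case $T\Sigma=\R\oplus\rho^*TX$, where $\R$ is spanned by the generator of the rotation. Let $V$ be the pull-back of $TX$, and pull back a spin structure on $TX\oplus TX$ from $X$. This relative spin structure is invariant under rotation.

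Statements (1)--(3) involve finitely many chain maps and chain homotopies. Each counts configurations of bounded Maslov index, and the Hamiltonian perturbations needed for transversality can be arbitrarily small. We choose all data close to $J_0$. By Lemma \ref{LemPos}, all these maps and homotopies then have coefficients in $R$. So (1)--(3) hold for
$$\mathcal{C}=CM^*(\Sigma)\otimes R,\qquad \mathcal{H}=H^*(\mathcal{C}),$$
and also for $\mathcal{C}/\m\mathcal{C}$. The complex $\mathcal{C}$ vanishes in negative degrees, and $\mathcal{C}^0=\K x_0$.

By the product formula for Gromov--Witten invariants, pull-back from either factor of $W$ is multiplicative. On the factor $M$ the sign in (3) is trivial, and a class $A$ has weight $T^A$. On the factor $X$, conjugating the domain identifies $J_X$-spheres of class $C$ with $(-J_X)$-spheres of class $-C$, which have weight $T^{\pi_{X*}C}u^{p(C)}$. This identification changes the orientation of the moduli space by $(-1)^{\dim_\C X+c_1(TX)(C)}$, and that of $X$ by $(-1)^{\dim_\C X}$. The resulting sign $(-1)^{c_1(TX)(C)}$ cancels the sign in (3). We obtain unital homomorphisms
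$$\boxed{QH^*(M;\Lambda_+)\stackrel{\alpha}{\longrightarrow}\mathcal{H}\stackrel{\beta}{\longleftarrow}QH^*(X;R)}$$
of $\Lambda_+$-algebras and of $R$-algebras respectively.

A holomorphic disc of weight $1$ has zero area, so it is constant. By Lemma \ref{LemPos}, $\mathcal{C}/u\mathcal{C}$ is therefore the Morse complex of $\Sigma$ over $\Lambda_+$. This gives a long exact sequence
\begin{equation}\label{EqLES}
\cdots\to\mathcal{H}^{*-2r}\stackrel{u}{\longrightarrow}\mathcal{H}^*\stackrel{j}{\longrightarrow}H^*(\Sigma;\Lambda_+)\to\mathcal{H}^{*-2r+1}\to\cdots
\end{equation}
and, by (2), for $a\in H^*(M)$ and $a'\in H^*(X)$,
\begin{equation}\label{EqRes}
j\alpha(a)=a|_\Sigma,\qquad j\beta(a')=\rho^*a'.
\end{equation}

\subsection{The contribution of the fibre discs}

\begin{lemma}\label{LemRel}
$\alpha(e)=u\cdot 1$ and $\beta(\xi)=0$.
\end{lemma}
\begin{proof}
\emph{Reduction to one count.} The pull-back of $e$ to $W$ is dual to $Z=B\times X$, which is disjoint from $\Sigma$. So the disc meeting $Z$ is non-constant, and the cochain $\CO(Z)$, of degree $2r$, lies in $u\mathcal{C}^0=\K\,ux_0$. A configuration of total weight $u$ contains only one non-constant disc. Hence the coefficient of $ux_0$ is the signed number of holomorphic discs $v$ with
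\begin{equation}\label{EqCount}
\mathrm{weight}(v)=u,\qquad v(0)\in Z,\qquad v(1)=x_0.
\end{equation}
We show that for $J_0$ there is exactly one stable solution, and that it is regular and positive. The count is then $1$ for all nearby data.

\emph{Uniqueness.} All components of a stable solution have $A=0$, so they lie in $E_y\times\P(E_y)$ for $y=\pi(x_0)$. Each non-constant one has $k\geq1$, so there is only one. It is not a sphere, since the whole curve would then lie in $\{x_0\}\times X$ and miss $Z$. So it is a disc $(v_1,v_2)$, and stability excludes further components. Write $v_1(z)=\sum_{i\geq1}a_iz^i$. The boundary condition gives $\sum|a_i|^2=1$, and
$$1=k(v)=\sum i\,|a_i|^2+\int v_2^*(-\omega_\P).$$
The last term is non-negative. So $v_1$ is linear and $v_2$ is constant, that is, $v=v_{x_0}$.

\emph{Regularity.} The linearization of \eqref{EqCount} has index $0$, so we must show that its kernel vanishes. The projection $W\to(B\times B,J_B\oplus-J_B)$ is holomorphic and is constant on $v$. So a kernel element projects to a holomorphic disc in $T_yB\oplus\overline{T_yB}$ with boundary on the diagonal. This disc is constant, and it vanishes at $1$.

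The kernel element is therefore a pair $(\zeta,\eta)$ tangent to $E_y\times\P(E_y)$, with $\zeta$ holomorphic and $\zeta(0)=0$. Write $\zeta=z\zeta'$. Along the boundary, multiplication by $z$ is the differential of the rotation. So $(\zeta',\eta)$ is holomorphic with boundary in the fixed totally real space $T_{x_0}\Sigma$. It is constant, and it vanishes at $1$.

\emph{Sign.} Dividing the $E_y$-component by $z$ has identified the constrained linear problem with that of a constant disc through $x_0$. The constraint at $0$ is complex linear. On the boundary the identification is given by the rotation, which preserves the relative spin structure and acts trivially on $V$. So $v_{x_0}$ has the sign of the constant disc, which is $+1$. This proves $\alpha(e)=u\cdot 1$.

\emph{The class $\xi$.} If $r\geq2$, then $j\beta(p)=\rho^*p=0$, because $\rho^*\mathcal{O}(-1)$ is trivial. By \eqref{EqLES}, $\beta(p)\in u\mathcal{H}^{2-2r}=0$.

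If $r=1$, pull $E$ back to $W=M\times B$ from the second factor. On the graph of $\pi$ this bundle has the tautological section $(w,\pi(w))\mapsto w$. Extend it to a section over $W$ transverse to zero, with zero set $Z'$. Then $Z'$ is dual to the pull-back of $c_1(E)$ and is disjoint from $\Sigma$. So $\beta(c_1(E))$ is given by the count \eqref{EqCount} with $Z'$ in place of $Z$. The $J_0$-discs of weight $u$, and their infinitesimal deformations, lie in the graph of $\pi$. There $Z'$ and $Z$ cut out, transversely, the same cooriented submanifold. So the two counts agree, and $\beta(c_1(E))=u\cdot 1$.
\end{proof}

\section{Calculation of $QH^*(M)$ and $SH^*(M)$}\label{SecProof}

\subsection{The Floer cohomology of the sphere bundle}

\begin{proposition}\label{PropAlpha}
The map $\alpha:QH^*(M;\Lambda_+)\to\mathcal{H}$ is an isomorphism.
\end{proposition}
\begin{proof}
We first work modulo $\m$. Let $\overline{\mathcal{H}}$ be the cohomology of $\mathcal{C}/\m\mathcal{C}=CM^*(\Sigma)[u]$, and let $U=H^*(B)$. The quantum product of $M$ reduces to the cup product. So we have a ring homomorphism $\overline\alpha:U\to\overline{\mathcal{H}}$, with $\overline\alpha(e)=u\cdot1$ by Lemma \ref{LemRel}.

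Suppose that $\K$ is a field. Since $e$ is nilpotent in $U$, a power of $u$ annihilates the finitely generated $\K[u]$-module $\overline{\mathcal{H}}$. So $\overline{\mathcal{H}}$ is finite dimensional. Write $P(\cdot)$ for the Poincar\'e polynomial in a variable $s$. The analogue of \eqref{EqLES} for $\overline{\mathcal{H}}$ and the Gysin sequence of $\Sigma\to B$ give
\begin{equation}\label{EqPoin}
P(\overline{\mathcal{H}}/u\overline{\mathcal{H}})+s^{2r-1}P(\ker u)=P(H^*(\Sigma))=P(U/eU)+s^{2r-1}P(\ker e).
\end{equation}
The kernel and the cokernel of an endomorphism have equal dimension, so setting $s=1$ gives $\dim\overline{\mathcal{H}}/u\overline{\mathcal{H}}=\dim U/eU$. By \eqref{EqRes} and the Gysin sequence, the composite
$$U/eU\longrightarrow\overline{\mathcal{H}}/u\overline{\mathcal{H}}\longrightarrow H^*(\Sigma)$$
is injective. So the first arrow is an isomorphism. The image of $\overline\alpha$ is preserved by $u$, so $\overline\alpha$ is surjective by induction on the degree. Moreover \eqref{EqPoin} now gives $P(\ker u)=P(\ker e)$. Therefore
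\begin{align*}
(1-s^{2r})P(\overline{\mathcal{H}})&=P(\overline{\mathcal{H}}/u\overline{\mathcal{H}})-s^{2r}P(\ker u)\\
&=P(U/eU)-s^{2r}P(\ker e)=(1-s^{2r})P(U),
\end{align*}
and $\overline\alpha$ is an isomorphism.

If $\K=\Z$, the mapping cone of the chain map underlying $\overline\alpha$ is free of finite rank in each degree. We have shown that it is acyclic over every field, so it is acyclic.

Finally, filter the cone of the chain map underlying $\alpha$ by the degree of the coefficient in $\Lambda_+$. This filtration is finite in each total degree. Its graded pieces are direct sums of shifted copies of the cone of $\overline\alpha$. So the cone of $\alpha$ is acyclic.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}
By Lemma \ref{LemRel} and Proposition \ref{PropAlpha}, $\alpha^{-1}\beta$ induces a homomorphism of graded $\Lambda_+$-algebras
$$\Phi:QH^*(X;R)/(\xi)\to QH^*(M;\Lambda_+),\qquad \Phi(u)=e.$$
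By \eqref{EqLES} and \eqref{EqRes}, $\alpha(\pi^*a)-\beta(\pi_X^*a)\in u\mathcal{H}$ for all $a\in H^*(B)$. Since $\alpha$ is surjective, $\mathcal{H}=\mathrm{im}\,\beta+u\mathcal{H}$. As $\beta$ is $R$-linear, induction on the degree shows that $\beta$ is surjective. Hence so is $\Phi$.

By Lemma \ref{LemGen}, $\Phi\circ\iota$ is then a surjective endomorphism of $H^*(B)\otimes\Lambda_+$. A surjective endomorphism of a finitely generated module over a commutative ring is injective. Since $\iota$ is surjective, $\Phi$ is injective. This proves the first isomorphism.

For the second, extend the coefficients from $\Lambda_+$ to $\Lambda$, invert $u$ and $e=\Phi(u)$, and apply Lemma \ref{LemLoc}. \qed

\section{The first Chern class of a Fano manifold}\label{SecFano}

\subsection{The quantum period}
Let $B$ be a Fano manifold of dimension $b\geq1$, and abbreviate $c_1=c_1(TB)$. We use that the algebraic and symplectic Gromov--Witten invariants of a projective manifold agree \cite{LT,Siebert}. For $k\geq2$ put
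$$G_k=\sum_{c_1(A)=k}\langle\psi^{k-2}[\pt]\rangle^B_{0,1,A},$$
and put $G_1=0$. The sums are finite because $c_1$ is ample. Define
$$G(y)=1+\sum_{k\geq2}G_ky^k,\qquad \boxed{g(y)=\sum_{k\geq2}(-1)^{k-1}(k-1)!\,G_k\,y^k}$$
The series $G$ is the quantum period of $B$. We will show that $g\neq0$, that $\exp(-g)$ has integer coefficients, and that $g$ would be entire if $c_1$ were nilpotent. These three statements are incompatible.

The first is a standard argument with minimal rational curves.

\begin{lemma}\label{LemMori}
$G_k>0$ for some $k\geq 2$.
\end{lemma}
\begin{proof}
Choose a very general point $x\in B$. By Mori's theorem some rational curve passes through $x$, and all rational curves through $x$ are free \cite[V.1.6, II.3.11]{Kollar}. Let $k\geq2$ be the least anticanonical degree of such a curve. Let $\mathcal{M}$ be the space of one-pointed genus $0$ stable maps of degree $k$ which send the marked point to $x$.

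By minimality and the ampleness of $c_1$, each of these maps has irreducible domain and is birational onto its image. Being free, it is unobstructed, and the evaluation map is smooth at it. So $\mathcal{M}$ is non-empty, smooth and projective of pure dimension $k-2$, and $G_k=\int_{\mathcal{M}}\psi^{k-2}$.

Let $\mathcal{U}\to\mathcal{M}$ be the universal $\P^1$-bundle, $S$ its marked section, and $f:\mathcal{U}\to B$ the universal map. Put $\eta=f^*c_1$. Then $\eta|_S=0$ and $S|_S=-\psi$. The class $\eta-kS$ has degree $0$ on the fibres, so it is pulled back from $\mathcal{M}$. Restricting to $S$ shows that $\eta=k(S+\psi)$. Since $\eta\cdot S=0$,
$$\int_{\mathcal{U}}\eta^{k-1}=k^{k-2}\int_{\mathcal{U}}\eta\,\psi^{k-2}=k^{k-1}G_k.$$

Suppose that $f$ contracted a curve to a point $x'\neq x$. That curve is not a fibre of $\mathcal{U}$, and only finitely many points of $\mathcal{M}$ have a given image in $B$. So we would have a complete non-constant family of irreducible reduced rational curves through both $x$ and $x'$. This contradicts bend-and-break \cite[II.5]{Kollar}. Hence $f$ is generically finite on each component of $\mathcal{U}$. As $c_1$ is ample, the integral is positive.
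\end{proof}

\subsection{Integrality of the mirror map}
Let $Y=\P(K_B\oplus\mathcal{O})$, with zero section $D_0$, section at infinity $D_\infty$, and fibre class $\phi$. Then
$$D_0=D_\infty-c_1,\qquad D_0D_\infty=0,\qquad c_1(TY)=2D_\infty.$$
The divisor $D_\infty$ is nef, because its normal bundle is ample. Write curve classes as $A+m\phi$, with $A$ a class in the zero section. Such a class has intersection number $m$ with $D_\infty$ and $m-c_1(A)$ with $D_0$. Define
$$F(y)=\sum_A\langle[\pt]\rangle^Y_{0,1,A+\phi}\;y^{c_1(A)},$$
where $A$ runs over zero and the effective classes of $B$.

\begin{lemma}\label{LemInt}
$F\in\Z[[y]]$.
\end{lemma}
\begin{proof}
Fix $A$ and a K\"ahler form on $Y$. Let $J$ be a tame almost complex structure close to the integrable one. By Gromov compactness, every $J$-sphere of area at most that of $A+\phi$ has non-negative intersection number with $D_\infty$. So a stable $J$-curve of class $A+\phi$ has exactly one component with intersection number $1$. That component is simple and has Chern number $2$, and all the others have Chern number $0$.

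Take $J$ generic \cite[Chapters 3, 6]{MS}. The simple spheres of Chern number $0$ sweep out a set of real codimension at least $4$. The simple spheres of Chern number $2$ through a generic point form a $0$-dimensional family. So the former miss both the point and the latter spheres. Hence the stable curves of class $A+\phi$ through the point form a finite set of regular simple spheres. The invariant is their signed number.
\end{proof}

We use Brown's mirror theorem for toric bundles \cite[Theorem 1]{Brown}, conjectured by Elezi. For a projective manifold let $J_0=1$, and for a class $A\neq 0$ let
$$J_A=\mathrm{ev}_*\frac{[\overline{\mathcal{M}}_{0,1}(A)]^{\mathrm{vir}}}{z(z-\psi)}$$
be the coefficients of the small $J$-function. For a divisor $D$ and $m\in\Z$ put
$$\Pi(D,m)=\frac{\prod_{i\leq0}(D+iz)}{\prod_{i\leq m}(D+iz)}.$$
The theorem says that $zI$, with $z$ replaced by $-z$, lies on Givental's cone for $Y$, where
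$$I=\sum_{A,m}Q^{A+m\phi}\;J^B_A\;\Pi(D_\infty,m)\,\Pi(D_0,m-c_1(A)).$$
In particular, if $I=1+\tau/z+O(z^{-2})$ with $\tau$ a series with values in $H^2(Y)$, then $I$ is the $J$-function of $Y$ at $\tau$. By the divisor equation this means
\begin{equation}\label{EqBrown}
I=\exp(\tau/z)\sum_C Q^C\exp(\tau\cdot C)\,J^Y_C.
\end{equation}

\begin{lemma}\label{LemMirror}
The series $h=\exp(-g)$ satisfies $h(y)=F(y\,h(y))$. Hence $h\in1+y\Z[[y]]$.
\end{lemma}
\begin{proof}
Specialize $Q^{A+m\phi}=y^kx^m$, where $k=c_1(A)$. Terms of $I$ with $m<0$ contain the factor $D_0D_\infty=0$. Give $z$ and $H^2$ degree $1$. The term indexed by $(A,m)$ is then homogeneous of degree $-2m$, so the terms with $m\geq1$ are $O(z^{-2})$.

For $m=0$ and $A\neq0$ the term is $y^kJ_A^B\,D_0(D_0-z)\cdots(D_0-(k-1)z)$. The $H^0$-components of the $J^B_A$ with $c_1(A)=k$ add up to $G_kz^{-k}$. Therefore
$$I=1+g(y)D_0/z+O(z^{-2}),$$
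and \eqref{EqBrown} holds with $\tau=gD_0$.

Now compare the $H^0$-components of the coefficients of $x^1$ in \eqref{EqBrown}. On the left, $A=0$ contributes $z^{-2}$. The terms with $k=1$ contribute nothing since $G_1=0$, and those with $k\geq2$ are divisible by $D_0$. On the right we get
$$z^{-2}\sum_A\langle[\pt]\rangle^Y_{0,1,A+\phi}\;y^k\exp((1-k)g)=z^{-2}\,h^{-1}F(yh).$$
So $h=F(yh)$. The coefficient of $y^i$ in $F(yh)$ is an integer polynomial in the coefficients of $F$ and the lower coefficients of $h$. Integrality follows from Lemma \ref{LemInt} by induction.
\end{proof}

\begin{proposition}\label{PropRadius}
The radius of convergence of $g$ is at most $1$. Equivalently,
$$\limsup_{k\to\infty}|k!\,G_k|^{1/k}\geq1.$$
\end{proposition}
\begin{proof}
Otherwise $h=\exp(-g)$ is holomorphic and nowhere zero on a disc of radius greater than $1$. Its coefficients are integers tending to $0$, so $h$ is a polynomial with $h(0)=1$. If $h$ were not constant, the product of its roots would have modulus at most $1$, and some root would lie in the closed unit disc. So $h=1$ and $g=0$, contradicting Lemma \ref{LemMori}.
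\end{proof}

The upper limit above is the A-model conifold value of \cite{GHIKLS}. Its positivity was anticipated in \cite[Section 4]{LKH}.

\subsection{Proof of Theorem \ref{ThmFano}}
Let $K_y$ be quantum multiplication by $c_1$ on $H^{\mathrm{even}}(B;\C)$, where a class $A$ has weight $y^{c_1(A)}$. Let $\mu$ act on $H^{2i}$ as multiplication by $i$. Then $K_y$ is polynomial in $y$, and by homogeneity $K_y=y\cdot y^{-\mu}K_1y^{\mu}$.

Define a formal series $s(y)$ with values in $H^{\mathrm{even}}(B;\C)$ by
$$\int_B s(y)\,a=\int_B[\pt]\,a+\sum_{A\neq0}\sum_{i\geq0}\langle a,\psi^i[\pt]\rangle^B_{0,2,A}\;y^{c_1(A)}.$$
This is the column of Givental's fundamental solution belonging to the point class. It has no logarithmic terms because $c_1\cup[\pt]=0$. It satisfies the quantum differential equation $y\,s'=K_ys$ \cite[Section 10.2]{CK}, and the string equation gives $\int_Bs=G$.

The equation has a regular singular point at $0$ and no other singular point in $\C$. So the formal solution $s$ converges, and is entire. The entire function $\hat s=y^\mu s$ satisfies
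$$\hat s'=(K_1+\mu/y)\,\hat s.$$

Suppose that $K_1$ is nilpotent, and let $\varepsilon>0$. There is a norm on $H^{\mathrm{even}}(B;\C)$ with $\|K_1\|\leq\varepsilon$. Gronwall's inequality along rays gives $\|\hat s(y)\|\leq C|y|^{\|\mu\|}\exp(\varepsilon|y|)$ for $|y|\geq1$. Hence $|G(y)|\leq C'\exp(2\varepsilon|y|)$ on $\C$. Cauchy's estimate on the circle of radius $k/2\varepsilon$, together with $k!\leq k^k$, yields
$$|k!\,G_k|\leq C'(6\varepsilon)^k.$$
For $\varepsilon<1/6$ this contradicts Proposition \ref{PropRadius}. \qed

\subsection{Proof of Corollary \ref{CorNonzero}}
The bundle $K_B^{-1}$ is a product of two ample bundles, so $B$ is Fano. The total space is $J$-monotone, with $\sigma$ a K\"ahler form for $K_B^{-1}\otimes L$. We claim that $c$ is not nilpotent in $QH^*(B;\Q[\Gamma])$. If $M$ is monotone this is Theorem \ref{ThmFano}.

In general, let $K$ and $P$ be quantum multiplication by $c_1$ and by $c$ on the even part of $QH^*(B;\Q[\Gamma])$. These operators commute. Define derivations by $\partial_Kq^A=c_1(A)q^A$ and $\partial_Pq^A=c(A)q^A$. The divisor axiom and homogeneity give
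$$\partial_PK=\partial_KP=P+P\mu-\mu P.$$
So for all $i\geq1$,
$$\partial_P\,\tr K^i=i\,\tr(K^{i-1}\partial_PK)=i\,\tr(K^{i-1}P).$$
If $P$ were nilpotent, the right hand side would vanish. Since $c(A)<0$ for every non-zero effective class, $\tr K^i$ would equal its constant term. That term is the trace of cup product by $c_1^i$, which is $0$. Then $K$ would be nilpotent, contradicting Theorem \ref{ThmFano}. This proves the claim.

Thus $a_A\neq0$ for some $A\neq0$, and Corollary \ref{CorRank} gives $SH^*(M)\neq0$ in characteristic $0$. The number $a_A$ is an integer. So the same conclusion holds in every characteristic which divides neither $a_A$ nor the order of the torsion subgroup of $H^*(B;\Z)$. \qed

\begin{thebibliography}{99}

\bibitem{AK} P. Albers, J. Kang, \emph{Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence}, arXiv:2207.07179.

\bibitem{BC1} P. Biran, O. Cornea, \emph{Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221.

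\bibitem{BC2} P. Biran, O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009).

\bibitem{Brown} J. Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. 2014, no. 19.

\bibitem{Chan} K. Chan, \emph{A formula equating open and closed Gromov--Witten invariants and its applications to mirror symmetry}, Pacific J. Math. 254 (2011).

\bibitem{CLT} K. Chan, S.-C. Lau, H.-H. Tseng, \emph{Enumerative meaning of mirror maps for toric Calabi--Yau manifolds}, Adv. Math. 244 (2013).

\bibitem{CC} F. Charette, O. Cornea, \emph{Categorification of Seidel's representation}, Israel J. Math. 211 (2016).

\bibitem{CG} T. Coates, A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem{CK} D. Cox, S. Katz, \emph{Mirror symmetry and algebraic geometry}, AMS, 1999.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

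\bibitem{Galkin} S. Galkin, \emph{The conifold point}, arXiv:1404.7388.

\bibitem{GHIKLS} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li, Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, preprint, 2024.

\bibitem{IK} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem{JK} H. Jo, J. Kang, \emph{Biran decomposition and relative symplectic cohomology}, arXiv:2610.01334.

\bibitem{Johnston} S. Johnston, \emph{Quantum periods, toric degenerations and intrinsic mirror symmetry}, arXiv:2501.01408.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LLL} S.-C. Lau, N. C. Leung, Y.-L. L. Li, \emph{Equivariant Lagrangian correspondence and a conjecture of Teleman}, arXiv:2312.13926.

\bibitem{LT} J. Li, G. Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).

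\bibitem{LKH} J. Lu, H.-Z. Ke, J. Hu, \emph{Exponential concentration for quantum periods via mirror symmetry}, arXiv:2605.16051.

\bibitem{Mandel} T. Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, arXiv:1903.12014.

\bibitem{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, AMS, 2004.

\bibitem{Oancea} A. Oancea, \emph{Fibered symplectic cohomology and the Leray--Serre spectral sequence}, J. Symplectic Geom. 6 (2008).

\bibitem{Perutz} T. Perutz, \emph{A symplectic Gysin sequence}, arXiv:0807.1863.

\bibitem{PT} D. Pomerleano, C. Teleman, \emph{Quantization commutes with reduction again: the quantum GIT conjecture I}, arXiv:2405.20301.

\bibitem{R1} A. F. Ritter, \emph{Floer theory for negative line bundles via Gromov--Witten invariants}, Adv. Math. 262 (2014), arXiv:1106.3975.

\bibitem{R2} A. F. Ritter, \emph{Circle-actions, quantum cohomology, and the Fukaya category of Fano toric varieties}, Geom. Topol. 20 (2016), arXiv:1406.7174.

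\bibitem{Siebert} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999).

\bibitem{Ton} D. Tonkonog, \emph{The closed-open string map for $S^1$-invariant Lagrangians}, Algebr. Geom. Topol. 18 (2018).

\bibitem{Ven} S. Venkatesh, \emph{The quantitative nature of reduced Floer theory}, arXiv:2003.07995.

\bibitem{Wis} J. Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).

\bibitem{Zap} F. Zapolsky, \emph{The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory}, arXiv:1507.02253.

\end{thebibliography}

\end{document}
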